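\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal inference for high-dimensional diffusions\\ from low frequency measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $dX_t=b(X_t)dt+\sqrt{2a(X_t)}\,dW_t$ be a reversible diffusion on the $d$-dimensional torus. Its diffusion matrix and the gradient of its potential are unknown $s$-H\"older functions, and each coordinate interacts with fewer than $k$ others along an unknown graph. The process is observed at times $0,D,\dots,ND$, where $D>0$ is arbitrary and fixed and $d$ may be far larger than $N$. We prove that the minimax rate for the pair $(a,b)$ in supremum norm is
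$$\big(\log(dN)/N\big)^{(s-1)/(2s+2+k)},$$
and that it is attained by an algorithm whose running time is polynomial in $d$ and $N$. Interactions of fixed strength are located from $O(\log d)$ observations. The proof turns the inverse problem into a fixed point iteration that contracts globally, by a factor independent of $d$. This also yields stability inequalities for the map from $a$ to the transition operator, with the optimal H\"older exponent and with constants that depend neither on the dimension nor on the mixing time.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The motion of $d$ coupled degrees of freedom in thermal equilibrium, such as the dihedral angles of a large molecule or the phases in a network of oscillators, is commonly modelled by a reversible diffusion. We take as state space the torus $\T^d$, $\T=\R/2\pi\mathbb Z$. The model is specified by a potential $U$ and a positive definite diffusion matrix $a$. Its generator is $e^{U}\nabla\cdot(e^{-U}a\nabla)$, its invariant probability measure is $\mu\propto e^{-U}dx$, and its paths solve
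\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dW_t,\qquad b_i=\sum_{j=1}^d\big(\partial_ja_{ij}-a_{ij}\partial_jU\big).
\end{equation}
We wish to recover $a$ and $b$ from $X_0,X_D,\dots,X_{ND}$ when the observation distance $D>0$ is not small. The potential can be read off from the equilibrium distribution. The matrix $a$ cannot, and at fixed $D$ it cannot be read off from squared increments either. It enters the data only through the transition operator $P_D$.

That $P_D$ identifies a reversible generator was observed by Hansen and Scheinkman \cite{HS95}. For $d=1$, Gobet, Hoffmann and Rei\ss\ \cite{GHR04} found the minimax rates, and Nickl and S\"ohl \cite{NS17} studied Bayesian procedures. The starting point of this article is the work of Nickl \cite{N24}, who treated reflected diffusions with $a=fI$ and constant $U$ in any fixed dimension. He proved stability estimates for $f\mapsto P_D$, posterior consistency, and the rate $N^{-(s-1)/(2s+2+d)}$ for $s$-smooth $f$ under a hypothesis related to the hot spots conjecture. Alberti, Barnes, Jambhale and Nickl \cite{ABJN} removed that hypothesis, and Giordano and Wang \cite{GW25} developed algorithms for the associated non-concave likelihood.

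This theory is confined to small $d$. The sample size it requires grows exponentially with the dimension, and its tools (Weyl asymptotics, two-sided heat kernel bounds, estimation of the whole operator $P_D$) all degenerate as $d\to\infty$. Large systems, however, are usually sparse: each coordinate interacts directly with a few others. Sparsity has been exploited for parametric drift estimation, see \cite{BI13,GM19,APP24,DJ26}, on the basis of continuous observations or of Euler-type approximations that become exact only as $D\to0$. Recent work on learning local generators of open quantum systems likewise uses short evolution times \cite{ACGRY,SZYW}. The difficulty at a fixed distance $D$ is that $P_D$ is not sparse even when its generator is. Between two measurements every coordinate has been influenced by every other one in its connected component, and direct interactions have to be separated from indirect ones.

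We show that this can be done at every observation distance, at a price that is only logarithmic in the dimension.

\begin{theorem}\label{intro}
Fix $D>0$, $k\in\mathbb N$ and a non-integer $s>k/2+4$. Suppose that $a$ and $\nabla U$ are $s$-H\"older, that each coordinate interacts with fewer than $k$ others along an unknown graph, and that $\mu$ satisfies a logarithmic Sobolev inequality. Then, uniformly in $d\ge k$ and $N\ge C\log(dN)$, the minimax rate for estimating all entries of $(a,b)$ in supremum norm from $X_0,X_D,\dots,X_{ND}$ is
$$\Big(\frac{\log(dN)}{N}\Big)^{\frac{s-1}{2s+2+k}}.$$
It is attained by an algorithm that needs no initial guess and runs in time polynomial in $d$ and $N$.
\end{theorem}

Theorems \ref{upper} and \ref{lower} contain the precise statements. The exponent is that of \cite{N24,ABJN}, with the ambient dimension $d$ replaced by the interaction size $k$. The logarithmic Sobolev inequality is automatic for constant $U$, and it is not needed if one observes independent short trajectories. To our knowledge this is the first result on non-parametric recovery of a diffusion matrix from low frequency data in growing dimension. For $k=d$ the sparsity assumption is void, and we obtain a globally convergent, rate optimal algorithm for all sufficiently regular reversible elliptic diffusions on $\T^d$.

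The method is as follows. Write $P_D=e^{-DA}$. Polynomials in $P_D$ are accessible in any dimension, because their matrix elements are lagged moments of the data. It is a familiar idea to approximate $A=-D^{-1}\log P_D$ by such polynomials \cite{S97}. At fixed $D$ the bias then decays very slowly in the degree, while the coefficients grow exponentially. We therefore keep the degree \emph{fixed}, compute the bias by simulating the current estimate, subtract it, and repeat. Bias correction by simulation goes back to \cite{GMR93,K95}. The new point is Theorem \ref{contract}: after a suitable preconditioning, one such step reduces the error by a constant factor, globally and uniformly in $d$. The same theorem gives dimension-free stability estimates (Theorem \ref{stab}). Its proof uses no information about individual eigenfunctions. It rests on parabolic estimates that are uniform in a few coordinates and of $L^2$ type in all the others.

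\section{Main results}

Throughout, $D>0$, $k\in\mathbb N$, $B\ge2$ and a non-integer $s>k/2+4$ are fixed, and $d\ge k$. For $S\subset[d]=\{1,\dots,d\}$, a function is \emph{$S$-local} if it depends only on $x_S=(x_i)_{i\in S}$. Its H\"older norm $\|\cdot\|_{C^\sigma}$ is the largest of the supremum norms and H\"older seminorms of the relevant partial derivatives. We write $U_i=\partial_iU$.

\begin{condition}\label{cond}
There is an undirected graph on $[d]$, with closed neighbourhoods $S_i\ni i$, such that:
\begin{itemize}
\item[(i)] $a$ is symmetric, $a\ge I/B$, and $a_{ij}=0$ for $j\notin S_i$;
\item[(ii)] for all $i,j$, the functions $a_{ij}$ and $U_i$ are $S_i$-local with $C^s$-norm at most $B$.
\end{itemize}
\end{condition}

Let $\Theta_d$ be the set of pairs $(a,U)$ that satisfy Condition \ref{cond} with $\max_i|S_i|\le k$. The interactions need not be weak, and the graph may have exponential volume growth.

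We use the following notation. For vector and matrix fields, $\|\cdot\|_\infty$ is the largest supremum norm of an entry. For a vector field $u$ set $\|u\|_{\dv}=\|u\|_\infty+\|\nabla\cdot u\|_\infty$. For a matrix field $v$ with rows $v_i$ set $\|v\|_\dv=\max_i\|v_i\|_\dv$ and $\bar v=(v+v^T)/2$. We write $\ip{u}{u'}=\int u\cdot u'\,d\mu$, without complex conjugation, and $\|\cdot\|$ for the norm of $L^2(\mu)$. The adjoint of $\nabla$ is $\nabla^*u=\sum_i(U_i-\partial_i)u_i$, and
$$\cE_v(\phi,\psi)=\sum_i\ip{v_i\cdot\nabla\phi}{\partial_i\psi},\qquad A_v=\nabla^*\bar v\nabla,\qquad P_{t,v}=e^{-tA_v}.$$
Thus $P_{t,a}$ is the transition operator of (\ref{sde}). Finally $e_\xi(x)=e^{\mathrm i\xi\cdot x}$, the unit vectors of $\R^d$ are $\mathbf 1_i$, and $\Xi$ consists of all $\mathbf 1_i$ and all $\mathbf 1_i+\mathbf 1_j$ with $i\ne j$.

\subsection{Dimension-free stability estimates}

Since $\nabla U$ is determined by the invariant measure, we compare two diffusions with the same potential. Their graphs may differ.

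\begin{theorem}\label{stab}
There are $m\in\mathbb N$ and $C>0$, depending only on $k,s,B,D$, such that for all $d$ and all $(a,U),(a',U)\in\Theta_d$, with drifts $b,b'$,
\begin{align}
\|a-a'\|_\infty+\|b-b'\|_\infty&\le C\max_{1\le l\le m,\ \xi\in\Xi}\|(P_{lD,a}-P_{lD,a'})e_\xi\|_{C^2},\label{lip}\\
\|a-a'\|_\infty+\|b-b'\|_\infty&\le C\,\|P_{D,a}-P_{D,a'}\|_{L^2(\mu)\to L^2(\mu)}^{\gamma},\qquad\gamma=\frac{2s-2}{2s+2+k}.\label{hol}
\end{align}
The right hand sides also bound $\sup_{t>0}\|P_{t,a}-P_{t,a'}\|_{L^2(\mu)\to L^2(\mu)}$. The exponent $\gamma$ in (\ref{hol}) cannot be increased.
\end{theorem}

No spectral gap is assumed, so the theorem covers metastable systems whose relaxation time grows with $d$.

\subsection{Optimal recovery of the coefficients and of the interaction graph}

We consider two sampling schemes.
\begin{itemize}
\item[(A)] One stationary trajectory $X_0,X_D,\dots,X_{ND}$ is observed, and $\mathrm{Ent}_\mu(u^2)\le B\|\nabla u\|^2$ for all smooth real $u$. For constant $U$ this inequality holds in every dimension with constant $2$, see \cite[Ch.~5]{BGL14}.
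\item[(B)] $N$ independent stationary trajectories are observed at times $0,D,\dots,mD$, where $m$ is the constant in the next theorem. There is no further assumption on $\mu$.
\end{itemize}
For $N\ge2$ define
\begin{equation}\label{rate}
K=\Big(\frac{N}{\log(dN)}\Big)^{1/(2s+2+k)},\qquad\eps=K^{1-s}.
\end{equation}
For a function $F$, let $\pi_jF$ be its Lebesgue average over $x_j$. On vector fields, $\pi_j$ averages over $x_j$ and in addition sets the $j$-th component to zero. The influence of $j$ on $i\neq j$ is
$$\sigma_{ij}=\|a_i-\pi_ja_i\|_\dv+\|U_i-\pi_jU_i\|_\infty .$$
The \emph{interaction graph} has the edges $\{i,j\}$ with $\sigma_{ij}+\sigma_{ji}>0$. It is the smallest graph for which Condition \ref{cond} holds.

\begin{theorem}\label{upper}
There are $m\in\mathbb N$ and $C,\eps_0>0$, depending only on $k,s,B,D$, such that the following holds in both schemes whenever $\eps\le\eps_0$. The randomised algorithm of Section \ref{algo} uses at most $C(dN)^{O(k)}$ operations. For every $(a,U)\in\Theta_d$ admitted by the scheme, with probability at least $1-1/(dN)$, its output satisfies
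$$\|\hat a-a\|_\infty+\|\hat b-b\|_\infty\le C\eps,$$
and the graph it returns is a subgraph of the interaction graph that contains every edge with $\sigma_{ij}>C\eps$.
\end{theorem}

In particular, if every edge has influence bounded below by a positive constant, the graph is recovered exactly from $O(\log d)$ observations. The rate cannot be improved in $N$ or in $d$, even if the potential is known.

\begin{theorem}\label{lower}
There are $c,\eps_0>0$, depending only on $k,s,B,D$, such that in both schemes and whenever $\eps\le\eps_0$,
$$\inf_{\tilde b}\ \sup_{a\ \mathrm{diagonal},\ (a,0)\in\Theta_d}\mathbb P_{a}\big(\|\tilde b-b\|_\infty\ge c\eps\big)\ge1/2.$$
The infimum is over all, possibly randomised, estimators.
\end{theorem}

\subsection{Inversion by a fixed point iteration}

\subsubsection{A contraction estimate}

Let $0<\eta<1$. There are real polynomials $q(z)=\sum_{l\le m}q_lz^l$ and $p(z)=\sum_{l\le m}p_lz^l$ and a function $g\in C^2[0,1]$, all depending only on $\eta$ and $D$, such that for $\lambda\ge0$ and $z=e^{-D\lambda}$,
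\begin{equation}\label{poly}
\lambda q(z)=p(z)+zg(z),\qquad\|g\|_{C^2}\le\eta,\qquad|1-q(z)|\le\eta(1+\lambda)^{1/2}.
\end{equation}
Indeed, take $q(z)=(1-(1-z)^n)^4$. Then $0\le1-q\le\min\{1,4(1-z)^n\}$, so the last inequality holds for $\lambda\ge\eta^{-2}$, and for the remaining $\lambda$ once $n$ is large. Since $z^4$ divides $q$, the function $G(z)=-q(z)\log z/(Dz)$ lies in $C^2[0,1]$. Choose a polynomial $\tilde p$ with $\|G-\tilde p\|_{C^2}\le\eta$, and set $p=z\tilde p$ and $g=G-\tilde p$.

Write $P=P_{D,a}$ and $P_v=P_{D,v}$. For a candidate matrix field $v$ define
\begin{equation}\label{Y}
Y_v(\phi,\psi)=\cE_v\big(\phi,\psi-q(P)\psi\big)+\ip{\phi}{p(P)\psi}+\ip{\phi}{P_vg(P_v)\psi}.
\end{equation}
The first two terms are lagged moments of the observed process. The third can be simulated from $v$, because $P_vg(P_v)=q(P_v)A_v-p(P_v)$. By (\ref{poly}),
\begin{equation}\label{fix}
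Y_a(\phi,\psi)=\cE_a(\phi,\psi).
\end{equation}

Call a real matrix field $v$ \emph{regular} for a given graph if $v_{ij}=0$ for $j\notin S_i$, each $v_{ij}$ is $S_i$-local with $\|v_{ij}\|_{C^s}\le B_1$, and $\bar v\ge I/(2B)$. The constant $B_1=B_1(k,s,B)\ge B$ is fixed in Section \ref{algo}. We do not require $v$ to be symmetric, so that its rows can be estimated separately.

\begin{theorem}\label{contract}
Let $(a,U)$ satisfy Condition \ref{cond} for a graph with $\max_i|S_i|\le2k$, and let $v$ be regular for that graph. Then for every $\xi\in\Xi$ and every smooth function $\phi$ of at most $k+2$ coordinates,
$$|Y_v(\phi,e_\xi)-\cE_a(\phi,e_\xi)|\le C\eta\,\|\phi\|_{L^1(\mu)}\,\|v-a\|_\dv,$$
where $C$ depends only on $k,s,B,D$, and not on $\eta$ or $d$.
\end{theorem}

Only the $L^1$-norm of $\phi$ appears, so $\phi$ may approximate a point mass. Hence $Y_v$ determines $a$ with an error of order $\eta\|v-a\|_\dv$, in the same norm.

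\subsubsection{The algorithm}\label{algo}

\emph{Test functions.} Fix a real $\mathcal K\in C_c^\infty((-1,1)^k)$ with integral one and vanishing moments of orders $1,\dots,\lfloor s\rfloor$. Let $\Phi$ consist of the functions $\phi(x)=K^k\mathcal K(K(x_S-z))$, where $|S|=k$ and $z$ runs through a grid in $\T^k$ of mesh of order $K^{-s}$. Put $\phi_\xi=\phi e_{-\xi}$. For symmetric $v$,
\begin{equation}\label{polar}
\cE_v(\phi_\xi,e_\xi)=\ip{\xi^Tv\xi}{\phi}+\mathrm i\sum_i\xi_i\ip{v_i}{\nabla\phi}.
\end{equation}
Given complex numbers $y(\phi,\xi)$, define $y_i(\phi)=\mathrm{Im}\,y(\phi,\mathbf 1_i)$, $y_{ii}(\phi)=\mathrm{Re}\,y(\phi,\mathbf 1_i)$ and, for $i\ne j$,
$$y_{ij}(\phi)=\tfrac12\big[\mathrm{Re}\,y(\phi,\mathbf 1_i+\mathbf 1_j)-y_{ii}(\phi)-y_{jj}(\phi)\big].$$
If all $y(\phi,\xi)$ are within $\delta$ of (\ref{polar}), then $y_{ij}(\phi)$ and $y_i(\phi)$ are within $2\delta$ of $\ip{v_{ij}}{\phi}$ and $\ip{v_i}{\nabla\phi}$.

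\emph{Candidates.} For $|S|=k$ let $\mathcal V_S$ be the set of real linear combinations of periodised Meyer wavelets in $x_S$ at levels $2^l\le K$, with coefficients bounded by $C(k,s)B2^{-l(s+k/2)}$. This is a box of dimension $O(K^k)$. By the wavelet description of H\"older spaces \cite[Sec.~4.3]{GN16}, its elements have $C^s$-norm at most some $B_1$. Moreover, every $S$-local function of $C^s$-norm at most $B$ is approximated by an element of $\mathcal V_S$ with error $O(K^{-s})$ in supremum norm.

\emph{Pruning.} Let $u$ be an $S$-local estimate of the row $a_i$, with components indexed by $S$. To \emph{prune $u$ at level $\sigma$} means to apply to it all those $\pi_j$, $j\in S\setminus\{i\}$, for which $\|u-\pi_ju\|_\dv\le2\sigma$, with suprema evaluated on the grid. The other $j\in S\setminus\{i\}$ \emph{survive}. Estimates of $U_i$ are pruned in the same way, using $\|\cdot\|_\infty$.

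\emph{Data blocks.} Let $J=\lceil\log_2(1/\eps)\rceil$, $N_1=\lfloor N/(6J)\rfloor$ and $I_0=\{1,\dots,\lfloor N/3\rfloor\}$. Let $I_1<\dots<I_J$ be intervals of $N_1$ integers, each preceded by a gap of $N_1$ integers, with intervals and gaps contained in $(N/2,N]$. In scheme (A) put $Z^t_l=X_{(t+l)D}$. In scheme (B) let $Z^t_l$ be the value of the $t$-th trajectory at time $lD$. We write $\hat\E_n$ for the average over $t\in I_n$ and omit the superscript $t$.

The constants $\eta,C_1,C_2,M,M_0,M_1$ below depend only on $k,s,B,D$ and are chosen in Section \ref{pfupper}.

\medskip
\noindent\textbf{Step 0.} For each $i$, find $S\ni i$ with $|S|=k$ and $F\in\mathcal V_S$ such that
$$\max_{\phi\in\Phi}\big|\hat\E_0[(F\phi-\partial_i\phi)(Z_0)]\big|\le M_0K^{-s}.$$
Prune $F$ at level $M_1K^{-s}$ and call the result $\hat U_i$. (This is a form of score matching \cite{H05}.) Set $v^{(0)}=I$ and $\delta_0=1+(k+1)B$.

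\medskip
\noindent\textbf{Step $n=1,\dots,J$.} With $v=v^{(n-1)}$ define
$$\hat\Lambda u=\sum_i(\hat U_i-\partial_i)(v_i\cdot\nabla u),\qquad\hat Au=\sum_i(\hat U_i-\partial_i)(\bar v_i\cdot\nabla u),$$
and let $\hat P=e^{-D\hat A}$ and $\hat R_\xi=q(\hat P)\hat Ae_\xi-p(\hat P)e_\xi$. For each $t\in I_n$, let $\tilde R_\xi(Z_0^t)$ be the Monte Carlo approximation of $\hat R_\xi(Z_0^t)$ from $N$ fresh Euler paths for the generator $-\hat A$, started at $Z^t_0$, with step size $D/(dN^2)$. The empirical version of (\ref{Y}) is
\begin{align}
y(\phi,\xi)={}&\hat\E_0\Big[\hat\Lambda\phi_\xi(Z_0)\Big(e_\xi(Z_0)-\sum_lq_le_\xi(Z_l)\Big)+\phi_\xi(Z_0)\sum_lp_le_\xi(Z_l)\Big]\notag\\
&+\hat\E_n\big[\phi_\xi(Z_0)\tilde R_\xi(Z_0)\big].\label{yhat}
\end{align}
Put $\tau_n=2C_1\eta\delta_{n-1}+M\eps$. For each $i$, find $S\ni i$ with $|S|=k$ and a vector field $u$, with $u_j\in\mathcal V_S$ for $j\in S$ and $u_j=0$ otherwise, such that for all $\phi\in\Phi$ and $j\in[d]$,
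\begin{equation}\label{LP}
\big|\hat\E_0[(u_j\phi)(Z_0)]-y_{ij}(\phi)\big|\le\tau_n,\qquad\big|\hat\E_0[(u\cdot\nabla\phi)(Z_0)]-y_i(\phi)\big|\le\tau_n.
\end{equation}
Prune $u$ at level $C_2\tau_n$ to obtain the row $v^{(n)}_i$. Set $\delta_n=(3k+1)C_2\tau_n$.

\medskip
\noindent\textbf{Output.} With $v=v^{(J)}$, return $\hat a=\bar v$ and $\hat b_i=\nabla\cdot v_i-\sum_jv_{ij}\hat U_j$, together with the edges $\{i,j\}$ for which $j$ survived in $\hat U_i$ or in $v_i$. If some step cannot be carried out, return $(I,0)$ and the empty graph.

\begin{remark}[Cost]\label{cost}
For given $i$ and $S$, each search is a linear feasibility problem with $O(K^k)$ variables and $O(d|\Phi|)$ constraints, where $|\Phi|=O(d^kN^{k/2})$. There are at most $(J+1)d^k$ such problems, and $O(dN^4)$ Euler steps in total. This gives the operation count in Theorem \ref{upper}. As usual we disregard rounding errors and count elementary functions and Gaussian draws at unit cost.
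\end{remark}

\begin{remark}[Scope]
Optimality refers to the pair $(a,b)$; we do not claim that $\eps$ is the best rate for $a$ alone. The algorithm uses $k,s,B$, and our constants, in particular $m$, are very large, so its interest at this stage is theoretical. We work with periodic rather than reflecting boundary conditions. Reversibility cannot simply be dropped: for $a=I$ the constant drifts $0$ and $(2\pi/D)\mathbf 1_1$ give the same $P_D$.
\end{remark}

\section{Proofs}

Constants in $\lesssim$ and $\simeq$, and those denoted by $c$ or $C$, depend only on $k,s,B,D$. Constants $C_\eta$ may depend on $\eta$ as well. None depends on $d$, $N$ or $K$. Complex functions are handled by taking real and imaginary parts. We set
$$r=\lfloor k/2\rfloor+2,\qquad\text{so that}\quad 2r>k+2\quad\text{and}\quad r+2<s.$$
In Sections \ref{back}--\ref{pfcontract} we work under the hypotheses of Theorem \ref{contract}. Note that $a$ is itself regular. By sparsity, the matrices $\bar v$ and $\nabla^2U$ have operator norm $O(1)$, and $\bar v-a$ has operator norm $O(\|v-a\|_\infty)$.

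\subsection{Analytical background}\label{back}

\subsubsection{Elliptic regularity}

Let $|\nabla^\nu u|$ be the Euclidean norm of the tensor of all derivatives $\partial_\alpha u$, $\alpha\in[d]^\nu$, and put $\|u\|_{H^\nu}=\sum_{l\le\nu}\|\nabla^lu\|$. By standard elliptic theory the domain of $(1+A_v)^{\nu/2}$ is $H^\nu(\T^d)$ for integers $\nu\le r+3$. We need bounds that are uniform in $d$.

\begin{lemma}\label{reg}
For regular $v$, integers $0\le\nu\le r+2$ and $\xi\in\Xi$,
$$\|u\|_{H^\nu}\lesssim\|(1+A_v)^{\nu/2}u\|,\qquad\|(1+A_v)^{(r+3)/2}e_\xi\|\lesssim1.$$
\end{lemma}

\begin{proof}
The first bound is clear for $\nu=0,1$. By induction it suffices to prove, for $1\le\nu\le r+1$ and smooth real $u$, that
\begin{equation}\label{step}
\|u\|_{H^{\nu+1}}\lesssim\|A_vu\|_{H^{\nu-1}}+\|u\|_{H^\nu}.
\end{equation}
For $\alpha\in[d]^\nu$ we have $\partial_\alpha A_vu=A_v\partial_\alpha u+\nabla^*R_\alpha+R'_\alpha$, where
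$$R_\alpha=[\partial_\alpha,\bar v]\nabla u,\qquad R'_\alpha=\sum_i[\partial_\alpha,U_i](\bar v\nabla u)_i.$$
By the Leibniz rule, $(R_\alpha)_i$ is a sum of terms $(\partial_\beta\bar v_{ij})\partial_{\alpha'}\partial_ju$, and $R'_\alpha$ is a sum of terms $(\partial_\beta U_i)(\partial_{\beta'}\bar v_{ij})\partial_{\alpha'}\partial_ju$. Here $\alpha$ is split into the subtuples shown, and $\beta$ is non-empty. The coefficients are bounded. They vanish unless $i$ and all entries of $\beta,\beta'$ lie within graph distance two of $j$. Hence each component of $R$ or $R'$ involves $O(1)$ derivatives of $u$, and each derivative of $u$ occurs in $O(1)$ components. By the Cauchy--Schwarz inequality,
$$\sum_\alpha\big(\|R_\alpha\|^2+\|R'_\alpha\|^2\big)\lesssim\|u\|^2_{H^\nu}.$$
Pair the commutator identity with $\partial_\alpha u$, sum over $\alpha$, and use ellipticity to obtain
$$\|\nabla^{\nu+1}u\|^2\lesssim\Big|\sum_{\alpha\in[d]^\nu}\ip{\partial_\alpha A_vu}{\partial_\alpha u}\Big|+\|u\|_{H^\nu}\|u\|_{H^{\nu+1}}.$$
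The sum equals $\sum_{\alpha\in[d]^{\nu-1}}\ip{\partial_\alpha A_vu}{\nabla^*\nabla\partial_\alpha u}$. The integrated Bochner identity
$$\|\nabla^*\nabla w\|^2=\|\nabla^2w\|^2+\ip{\nabla^2U\nabla w}{\nabla w}$$
shows that it is $O(\|A_vu\|_{H^{\nu-1}}\|u\|_{H^{\nu+1}})$. This proves (\ref{step}).

For the second bound, let $2\le\nu\le r+3$. The operator $A_v$ maps a function of $O(1)$ coordinates with $C^\nu$-norm $O(1)$ to a function of $O(1)$ coordinates with $C^{\nu-2}$-norm $O(1)$. Apply this repeatedly to $e_\xi$. If $r+3$ is odd, finish with $\|(1+A_v)^{1/2}u\|\lesssim\|u\|_{H^1}$.
\end{proof}

\subsubsection{Mixed norms}

Let $|S|\le2k+2$. The $U_i$ are bounded in $C^s$, so the conditional density of $x_S$ given the other coordinates is bounded above and below, and bounded in $C^s$, uniformly in the conditioning. The marginal density of $x_S$ has the same properties. If $\mu_{S^c}$ is the marginal law of the other coordinates, then
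\begin{equation}\label{prod}
\mu\simeq dx_S\otimes\mu_{S^c}.
\end{equation}
Now let $\kappa=|S|\le k+2$. For a scalar or tensor field $F$ define
$$\|F\|_{[S]}=\sup_{z\in\T^S}\|F(z,\cdot)\|_{L^2(\mu_{S^c})}.$$
Let $\mathcal B(z,\rho)=\{x:\mathrm{dist}(x_S,z)<\rho\}$. The Sobolev inequality on a $\kappa$-dimensional ball extends to Hilbert space valued functions by pairing with unit vectors. Together with (\ref{prod}) and scaling, it gives for $0<\rho\le1$
\begin{equation}\label{locsob}
\|F(z,\cdot)\|_{L^2(\mu_{S^c})}\lesssim\rho^{-\kappa/2}\big(\|1_{\mathcal B(z,\rho)}F\|+\rho^r\|F\|_{H^r}\big).
\end{equation}
From (\ref{prod}) and (\ref{locsob}) we get, for $S$-local $\phi$,
\begin{equation}\label{mixed}
\|F\|\lesssim\|F\|_{[S]}\lesssim\|F\|_{H^r},\qquad\int|\phi||F|\,d\mu\lesssim\|\phi\|_{L^1(\mu)}\|F\|_{[S]}.
\end{equation}

\subsection{Semigroup estimates and a perturbation identity}

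Duhamel's formula reads
\begin{equation}\label{duh}
P_{t,a}-P_{t,v}=\int_0^tP_{\tau,a}\nabla^*(\bar v-a)\nabla P_{t-\tau,v}\,d\tau.
\end{equation}
By the spectral theorem $\|\nabla P_{\tau,v}u\|\lesssim\tau^{-1/2}\|u\|$, and likewise for $a$. Since $\int_0^t(\tau(t-\tau))^{-1/2}d\tau=\pi$, we conclude that
\begin{equation}\label{forward}
\sup_{t>0}\|P_{t,a}-P_{t,v}\|_{L^2(\mu)\to L^2(\mu)}\lesssim\|v-a\|_\infty.
\end{equation}
The next lemma allows us to use (\ref{duh}) in the mixed norms. Its proof uses the exponential weights of Davies \cite{D89}, in the variables $x_S$ only.

\begin{lemma}\label{smooth}
For $|S|\le k+2$ and time-dependent vector fields $F_t$,
$$\Big\|\int_0^DP_{t,a}\nabla^*F_t\,dt\Big\|_{[S]}\lesssim\sup_{t\le D}\|F_t\|_{[S]}.$$
\end{lemma}

\begin{proof}
Let the supremum equal one, and put $F_t=0$ for $t>D$. By duality $\|(1+A_a)^{-1/2}\nabla^*F\|\lesssim\|F\|$, so Lemma \ref{reg} gives
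\begin{equation}\label{sm}
\|P_{t,a}\nabla^*F\|_{H^r}\lesssim(1+t^{-(r+1)/2})\|F\|.
\end{equation}
With (\ref{mixed}) this bounds the integral over $t\ge1$. It remains to show that the integral over $[\rho^2/4,\rho^2]$ has norm $O(\rho)$ for $\rho=1,\frac12,\frac14,\dots$

Fix $z\in\T^S$ and let $\chi(x)=\mathrm{dist}(x_S,z)/\rho$. For integers $j\ge0$ set
$$F^j_t=F_t1_{\{j\le\chi<j+1\}},\qquad u_j=\int_{\rho^2/4}^{\rho^2}P_{t,a}\nabla^*F_t^j\,dt,\qquad V_j=((j+1)\rho)^{\kappa/2}.$$
By (\ref{prod}) we have $\|F^j_t\|\lesssim V_j$, and then (\ref{sm}) gives $\|u_j\|_{H^r}\lesssim\rho^{1-r}V_j$.

Let $G$ be real, supported in $\mathcal B(z,\rho)$, with $\|G\|\le1$, and put $G_t=P_{t,a}G$. Since $|\nabla\chi|\le1/\rho$,
$$\frac d{dt}\|e^\chi G_t\|^2=-2\ip{a\nabla G_t}{\nabla(e^{2\chi}G_t)}\le-B^{-1}\|e^\chi\nabla G_t\|^2+C\rho^{-2}\|e^\chi G_t\|^2.$$
Gronwall's inequality yields $\int_0^{\rho^2}\|e^\chi\nabla G_t\|^2dt\lesssim1$. Therefore
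$$|\ip{G}{u_j}|\le\int_0^{\rho^2}|\ip{\nabla G_t}{F_t^j}|\,dt\lesssim e^{-j}\rho V_j,$$
which means $\|1_{\mathcal B(z,\rho)}u_j\|\lesssim e^{-j}\rho V_j$. Now apply (\ref{locsob}) with radius $\rho e^{-j/r}$:
$$\|u_j(z,\cdot)\|_{L^2(\mu_{S^c})}\lesssim\rho\,(j+1)^{\kappa/2}e^{-j(1-\kappa/(2r))}.$$
As $\kappa<2r$, the sum over $j$ is $O(\rho)$, uniformly in $z$.
\end{proof}

We also need to control the effect of replacing $\nabla U$ by an estimate. The following lemma is proved in Section \ref{aux}.

\begin{lemma}\label{drift}
Let $v$ be regular, let the $\hat U_i$ be $S_i$-local with $C^s$-norm at most $B_1$, and define $\hat R_\xi$ as in Section \ref{algo}. Then for $\xi\in\Xi$,
$$\|\hat R_\xi-P_vg(P_v)e_\xi\|_\infty\le C_\eta\max_i\|\hat U_i-U_i\|_\infty.$$
\end{lemma}

\subsection{Proof of Theorem \ref{contract}}\label{pfcontract}

Let $\phi$ be $S$-local with $|S|\le k+2$ and $\|\phi\|_{L^1(\mu)}=1$. Put $h=v-a$ and $w=e_\xi-q(P)e_\xi$. By (\ref{Y}) and (\ref{fix}),
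\begin{equation}\label{three}
Y_v(\phi,e_\xi)-\cE_a(\phi,e_\xi)=\cE_h(\phi,w)+\ip{\phi}{P[g(P_v)-g(P)]e_\xi}+\ip{\phi}{(P_v-P)g(P_v)e_\xi}.
\end{equation}
We show that each term is $O(\eta\|h\|_\dv)$.

\emph{First term.} Lemma \ref{reg} and the last inequality in (\ref{poly}) give
\begin{equation}\label{w}
\|w\|_{H^{r+2}}\lesssim\eta\|(1+A_a)^{(r+3)/2}e_\xi\|\lesssim\eta.
\end{equation}
Only the $O(1)$ rows with $S_i\cap S\neq\emptyset$ contribute to $\cE_h(\phi,w)$. Integrating by parts in each of them,
\begin{equation}\label{rows}
\cE_h(\phi,w)=\sum_{i:\,S_i\cap S\ne\emptyset}\ip{\phi}{(h_i\cdot\nabla U-\nabla\cdot h_i)\partial_iw-h_i\cdot\nabla\partial_iw}.
\end{equation}
By (\ref{mixed}) this is at most a constant times $\|h\|_\dv(\|\nabla w\|_{[S]}+\|\nabla^2w\|_{[S]})\lesssim\eta\|h\|_\dv$.

\emph{Second term.} Extend $g$ to a function on $\R$ supported in $[-1,2]$ with $C^2$-norm $O(\eta)$. By Plancherel's theorem its Fourier transform satisfies $\int|\theta||\hat g(\theta)|d\theta\lesssim\eta$. The operators $P$ and $P_v$ are self-adjoint on the same space $L^2(\mu)$, with spectra in $[0,1]$. In operator norm we thus have $\|e^{\mathrm i\theta P}-e^{\mathrm i\theta P_v}\|\le|\theta|\|P-P_v\|$. Fourier inversion and (\ref{forward}) give
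$$\|[g(P_v)-g(P)]e_\xi\|\lesssim\eta\|h\|_\infty.$$
The bound follows because $\|Pu\|_{[S]}\lesssim\|Pu\|_{H^r}\lesssim\|u\|$, by (\ref{mixed}) and Lemma \ref{reg}.

\emph{Third term.} Let $u_t=P_{D-t,v}g(P_v)e_\xi$. By Lemma \ref{reg} and $|g|\le\eta$,
$$\|\nabla u_t\|_{[S]}\lesssim\|u_t\|_{H^{r+1}}\lesssim\eta\|(1+A_v)^{(r+1)/2}e_\xi\|\lesssim\eta.$$
Use (\ref{duh}) and Lemma \ref{smooth} with $F_t=(\bar v-a)\nabla u_t$. This gives $\|(P_v-P)g(P_v)e_\xi\|_{[S]}\lesssim\eta\|h\|_\infty$, and (\ref{mixed}) completes the proof.\qed

\subsection{Proofs of stability estimates}

\subsubsection{Recovery from local moments}

In this subsection $K\ge1$ is arbitrary. By (\ref{prod}), all $\phi\in\Phi$ and all derivatives of order $|\alpha|\le2$ satisfy
\begin{equation}\label{phi}
\|\partial_\alpha\phi\|_{L^1(\mu)}\lesssim K^{|\alpha|},\qquad\|\partial_\alpha\phi\|\lesssim K^{|\alpha|+k/2},\qquad\|\partial_\alpha\phi\|_\infty\lesssim K^{|\alpha|+k}.
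\end{equation}
The difference of two functions of $k$ coordinates may depend on $2k$ coordinates. It is nevertheless detected by test functions of $k$ coordinates, which is why an unknown graph does not affect the exponent in (\ref{rate}).

\begin{lemma}\label{decode}
Let $|S|=|S'|=k$.
\begin{itemize}
\item[(a)] Let $\sigma\in\{s-1,s\}$. If $F$ is $S$-local, $F'$ is $S'$-local, and both have $C^\sigma$-norm $O(1)$, then
$$\|F-F'\|_\infty\lesssim\max_{\phi\in\Phi}|\ip{F-F'}{\phi}|+K^{-\sigma}.$$
\item[(b)] Let $u$ and $u'$ be $S$-local and $S'$-local vector fields, each with at most $k$ non-zero components, all of $C^s$-norm $O(1)$. Then $h=u-u'$ satisfies
$$\|h\|_\dv\lesssim\max_{\phi\in\Phi,\,j}|\ip{h_j}{\phi}|+\max_{\phi\in\Phi}|\ip{h}{\nabla\phi}|+K^{1-s}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\delta$ be the right hand side, and let $G(x_S)$ be the product of $\E_\mu[F-F'|x_S]$ and the marginal density of $x_S$. The marginal density of $x_{S\cup S'}$ is bounded in $C^s$, so $\|G\|_{C^\sigma}\lesssim1$. For the test function indexed by $S$ and $z$, the moment conditions on $\mathcal K$ give $\ip{F-F'}{\phi}=G(z)+O(K^{-\sigma})$. Since $G$ is Lipschitz and the mesh is $O(K^{-s})$, we get $\|G\|_\infty\lesssim\delta$. The same applies to $S'$, so
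$$\|F-\E_\mu[F'|x_S]\|_\infty+\|F'-\E_\mu[F|x_{S'}]\|_\infty\le C\delta.$$
Fix $x_{S\cap S'}$ and let osc denote the oscillation in the remaining variables. The conditional law of $x_{S'\setminus S}$ given $x_S$ dominates $c$ times the uniform law, and the same holds with $S$ and $S'$ exchanged. Hence
$$\mathrm{osc}\,F\le2C\delta+(1-c)\,\mathrm{osc}\,F',\qquad\mathrm{osc}\,F'\le2C\delta+(1-c)\,\mathrm{osc}\,F.$$
Both oscillations are therefore $O(\delta)$, and $|F-F'|\le|F-\E_\mu[F'|x_S]|+\mathrm{osc}\,F'\lesssim\delta$.

(b) Part (a) bounds $\|h\|_\infty$. Next, $\ip{\nabla\cdot h}{\phi}=\ip{h\cdot\nabla U}{\phi}-\ip{h}{\nabla\phi}$, and the first term on the right is $O(\|h\|_\infty)$. Apply (a) with $\sigma=s-1$ to $\nabla\cdot u$ and $\nabla\cdot u'$.
\end{proof}

\subsubsection{Proof of Theorem \ref{stab}}

The union of the two graphs has neighbourhoods of size at most $2k$, and $a'$ is regular for it. Let $h=a-a'$ and $P'=P_{D,a'}$. Identity (\ref{fix}) for the diffusion $(a',U)$ shows that
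$$Y_{a'}(\phi_\xi,e_\xi)-\cE_{a'}(\phi_\xi,e_\xi)=\cE_{a'}\big(\phi_\xi,[q(P')-q(P)]e_\xi\big)+\ip{\phi_\xi}{[p(P)-p(P')]e_\xi}.$$
Let $\Gamma_K$ be the maximum modulus of this expression over $\phi\in\Phi$ and $\xi\in\Xi$. Theorem \ref{contract} gives $|\cE_h(\phi_\xi,e_\xi)|\le C\eta\|h\|_\dv+\Gamma_K$. By (\ref{polar}) and Lemma \ref{decode}(b),
$$\|h\|_\dv\le C\big(\eta\|h\|_\dv+\Gamma_K+K^{1-s}\big),$$
with $C\ge1$ independent of $\eta$ and $K$. Fix $\eta=1/(2C)$, which fixes $m$. Then
\begin{equation}\label{absorb}
\|a-a'\|_\infty+\|b-b'\|_\infty\lesssim\|h\|_\dv\lesssim\Gamma_K+K^{1-s}.
\end{equation}
Integrating by parts as in (\ref{rows}) gives $|\cE_{a'}(\phi_\xi,u)|+|\ip{\phi_\xi}{u}|\lesssim\|u\|_{C^2}$. Thus $\Gamma_K$ is bounded by the right hand side of (\ref{lip}), and (\ref{lip}) follows as $K\to\infty$.

Alternatively, $\cE_{a'}(\phi_\xi,u)=\ip{A_{a'}\phi_\xi}{u}$ and $\|A_{a'}\phi_\xi\|\lesssim K^{2+k/2}$ by (\ref{phi}). Let $\Delta$ be the operator norm of $P-P'$. It is at most one, and $P^l-P'^l$ has norm at most $l\Delta$. Hence $\Gamma_K\lesssim K^{2+k/2}\Delta$. Choosing $K=\Delta^{-1/(s+1+k/2)}$ in (\ref{absorb}), or letting $K\to\infty$ if $\Delta=0$, proves (\ref{hol}). The statement about all $t>0$ follows from (\ref{forward}). Optimality of $\gamma$ is shown in Section \ref{pflower}.\qed

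\subsection{Concentration and mixing}

We use Bernstein's inequality in the following form, a consequence of \cite[Theorem 3.4]{P15}. Let $(Y_t)$ be a stationary Markov chain whose transition operator has norm at most $\lambda<1$ on centred $L^2$ functions. Then for bounded $F$, $n\ge1$ and $x>0$, with probability at least $1-4e^{-x}$,
\begin{equation}\label{bern}
\Big|\frac1n\sum_{t=1}^nF(Y_t)-\E F(Y_1)\Big|\le C(\lambda)\Big(\sqrt{\frac{x\,\E|F(Y_1)|^2}{n}}+\frac{x\|F\|_\infty}{n}\Big).
\end{equation}
In scheme (A) the logarithmic Sobolev inequality implies that $A_a$ has spectral gap at least $2/B^2$. So (\ref{bern}) applies to $(Z^t_0)$ with $\lambda=e^{-2D/B^2}$. For $l\le m$, the pairs $(Z^t_0,Z^t_l)$ with $t$ in a fixed residue class modulo $m+1$ also form a Markov chain. Its transition operator sends $F$ to $P^{m+1-l}\bar F$, evaluated at the second argument, where $\bar F(x)=\E[F(X_0,X_{lD})|X_0=x]$. The same $\lambda$ is therefore admissible. In scheme (B) the variables are independent.

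From now on $K$ is given by (\ref{rate}), so that $K^k\log(dN)/N=K^{-2s-2}$. Taking $\eps_0$ small makes $K$ and $N$ as large as we wish. In particular we may assume $N\ge6m$ and $N_1\ge K^k\log(dN)$.

\begin{lemma}\label{conc}
With probability at least $1-(dN)^{-2}$,
$$\big|(\hat\E_0-\E)\big[G(Z_0)\,\partial_\alpha\phi(Z_0)\,e_\xi(Z_l)\big]\big|\le C_\eta\|G\|_{C^r}K^{|\alpha|-s-1},$$
simultaneously for all $\phi\in\Phi$, $|\alpha|\le2$, $\xi\in\Xi\cup\{0\}$, $0\le l\le m$, and all functions $G$ of at most $k+2$ coordinates.
\end{lemma}

\begin{proof}
First let $G=e_\zeta$, where $\zeta\in\mathbb Z^d$ has at most $k+2$ non-zero entries. Apply (\ref{bern}) in each residue class with $x=C_\eta\log(dN)\log(e+|\zeta|)$. By (\ref{phi}) the deviation is at most $C_\eta K^{|\alpha|-s-1}\log(e+|\zeta|)$. There are at most $C_\eta(dN)^C$ choices of $\phi,\alpha,\xi,l$, the residue class and the support of $\zeta$. If the constant in $x$ is large, the failure probabilities therefore sum, over these choices and all $\zeta$, to at most $(dN)^{-2}$. A general $G$ is expanded in its Fourier series. Since $2r>k+2$, the Cauchy--Schwarz inequality gives $\sum_\zeta|\hat G(\zeta)|\log(e+|\zeta|)\lesssim\|G\|_{C^r}$.
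\end{proof}

\begin{lemma}\label{mix}
In scheme (A), for $t\ge1$, the law of $(X_0,X_t)$ is within total variation distance $C\sqrt d\,e^{-ct}$ of $\mu\otimes\mu$.
\end{lemma}

The proof is in Section \ref{aux}. By the Markov property, the same bound holds for the joint law of the entire past before a time gap of length $t$ and the entire future after it. Since $N_1\ge K\log(dN)$, for each $n\ge1$ we may treat $(Z^t_0)_{t\in I_n}$ as independent of everything used in Steps $0,\dots,n-1$, at a cost of $(dN)^{-3}$ in probability. In scheme (B) this independence is exact.

\subsection{Proof of Theorem \ref{upper}}\label{pfupper}

Let the $S_i$ be the neighbourhoods of the interaction graph. We work on the event of Lemma \ref{conc}.

\medskip
\noindent\textbf{i) Pruning.} The maps $\pi_j$ commute and do not increase H\"older norms. The divergence of $\pi_ju$ is the average of $\nabla\cdot u$ over $x_j$, so they do not increase $\|\cdot\|_\dv$ either. Suppose that a candidate $u$ satisfies $\|u-a_i\|_\dv\le\sigma$, where $\sigma$ exceeds a large multiple of $K^{-s}$. For $j\notin S_i$ we have $\pi_ja_i=a_i$, hence $\|u-\pi_ju\|_\dv\le2\sigma$, and $j$ does not survive. Every $j$ that is removed satisfies $\|u-\pi_ju\|_\dv\le3\sigma$, allowing for the grid. By telescoping, the pruned field is within $(3k+1)\sigma$ of $a_i$. It is $S_i$-local and its components outside $S_i$ vanish. The same argument applies to estimates of $U_i$.

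\medskip
\noindent\textbf{ii) Step 0.} We have $\int\partial_i\phi\,d\mu=\ip{U_i}{\phi}$. By Lemma \ref{conc}, uniformly over all candidates $F$,
$$\hat\E_0[(F\phi-\partial_i\phi)(Z_0)]=\ip{F-U_i}{\phi}+O(C_\eta K^{-s}).$$
If $M_0$ is large, the approximation of $U_i$ in $\mathcal V_S$, for any $S\supset S_i$, is feasible. By Lemma \ref{decode}(a), every feasible $F$ satisfies $\|F-U_i\|_\infty\le M_1K^{-s}$ for $M_1$ large. By i), $\hat U_i$ is $S_i$-local with $C^s$-norm at most $B_1$. Interpolating between $C^0$ and $C^s$,
\begin{equation}\label{score}
\|\hat U_i-U_i\|_\infty\le C_\eta K^{-s},\qquad\|\hat U_i-U_i\|_{C^1}\le C_\eta\eps.
\end{equation}

\medskip
\noindent\textbf{iii) Accuracy of the empirical moments.} Suppose that $v=v^{(n-1)}$ is regular. We claim that, outside an event of probability $3(dN)^{-3}$,
\begin{equation}\label{acc}
\max_{\phi\in\Phi,\ \xi\in\Xi}|y(\phi,\xi)-Y_v(\phi_\xi,e_\xi)|\le C_\eta\eps.
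\end{equation}

Consider the first line of (\ref{yhat}). The function $\hat\Lambda\phi_\xi$ is a sum of $O(1)$ terms $G\partial_\alpha\phi$ with $|\alpha|\le2$. Each $G$ is $e_{-\xi}$ times an $S_i$-local function, for some $i$, of $C^{s-1}$-norm $O(1)$. Lemma \ref{conc} is uniform in $G$, so replacing $\hat\E_0$ by the expectation, with $v$ and $\hat U$ held fixed, costs $C_\eta K^{1-s}=C_\eta\eps$. The result is $\ip{\hat\Lambda\phi_\xi}{w}+\ip{\phi_\xi}{p(P)e_\xi}$, with $w$ as in (\ref{w}). Moreover
$$\ip{\hat\Lambda\phi_\xi}{w}-\cE_v(\phi_\xi,w)=\sum_i\ip{\phi_\xi}{\nabla^*[(\hat U_i-U_i)w\,v_i]},$$
where only $O(1)$ indices contribute. By (\ref{mixed}), (\ref{w}) and (\ref{score}), this is at most $C_\eta\eps$ in modulus.

In the second line of (\ref{yhat}) we first replace $\tilde R_\xi$ by $\hat R_\xi$. By sparsity, the drift of $-\hat A$ and the field $\bar v$ have Lipschitz constants $O(1)$ for the Euclidean and Hilbert--Schmidt norms. So does $\sqrt{2\bar v}$, because $\bar v\ge I/(2B)$. The squared norms of the drift and of $\sqrt{2\bar v}$ are $O(d)$. The usual Gronwall argument for the Euler scheme therefore bounds the mean squared error, at times up to $mD$, by $C_\eta d$ times the step size, that is, by $C_\eta N^{-2}$. The functions $e_\xi$ and $\hat Ae_\xi$ have supremum norm and Lipschitz constant $O(1)$. The discretisation bias in (\ref{yhat}) is thus at most $C_\eta K^k/N\le C_\eta\eps$. Given the data and the earlier steps, the second line is an average of $NN_1$ independent terms bounded by $C_\eta K^k$. By Hoeffding's inequality and a union bound over $\phi,\xi$, with probability at least $1-(dN)^{-3}$ all Monte Carlo errors are at most
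$$C_\eta K^k\sqrt{\log(dN)/(NN_1)}\le C_\eta\eps.$$

Next, $\hat R_\xi$ is bounded by $C_\eta$ and is determined by the earlier steps. By the discussion after Lemma \ref{mix}, together with (\ref{bern}), (\ref{phi}) and a union bound, with probability at least $1-2(dN)^{-3}$ we have for all $\phi,\xi$
$$\big|\hat\E_n[(\phi_\xi\hat R_\xi)(Z_0)]-\ip{\phi_\xi}{\hat R_\xi}\big|\le C_\eta\sqrt{K^k\log(dN)/N_1}\le C_\eta\sqrt J\,K^{-s-1}\le C_\eta\eps.$$
Finally, Lemma \ref{drift} and (\ref{score}) allow us to replace $\hat R_\xi$ by $P_vg(P_v)e_\xi$ at cost $C_\eta\eps$. This proves (\ref{acc}).

\medskip
\noindent\textbf{iv) The iteration.} We prove by induction that $v^{(n)}$ is regular and that $\|v^{(n)}-a\|_\dv\le\delta_n$. This holds for $n=0$. If it holds for $n-1$, then Theorem \ref{contract}, (\ref{phi}) and (\ref{acc}) give
$$|y(\phi,\xi)-\cE_a(\phi_\xi,e_\xi)|\le C_1\eta\delta_{n-1}+C_\eta\eps.$$
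This defines $C_1$, which does not depend on $\eta$. By (\ref{polar}) and Lemma \ref{conc}, for every candidate $u$ the two differences in (\ref{LP}) are within $2C_1\eta\delta_{n-1}+C_\eta\eps$ of
\begin{equation}\label{pop}
\ip{u_j-a_{ij}}{\phi}\qquad\text{and}\qquad\ip{u-a_i}{\nabla\phi},
\end{equation}
respectively. If $u$ is the wavelet approximation of $a_i$ for some $S\supset S_i$, both quantities in (\ref{pop}) are $O(\eps)$ by (\ref{phi}). Hence (\ref{LP}) is feasible once $M$ is large enough, depending on $\eta$. For any solution, both quantities in (\ref{pop}) are then at most $2\tau_n$ in modulus. Since $\eps\le\tau_n$, Lemma \ref{decode}(b) gives $\|u-a_i\|_\dv\le C_2\tau_n$. This defines $C_2\ge1$, which does not depend on $\eta$ either. By i), $v^{(n)}$ has the locality and smoothness required of a regular field, and
$$\|v^{(n)}-a\|_\dv\le\delta_n=\vartheta\delta_{n-1}+C_3\eps,\qquad\vartheta=2(3k+1)C_1C_2\eta,\quad C_3=(3k+1)C_2M.$$

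We now choose the constants. First fix $\eta$ so that $\vartheta\le1/(4kB\delta_0)$; in particular $\vartheta\le1/2$. This fixes $m$, and then $M_0,M_1,M$. Lastly choose $\eps_0$ so small that $2C_3\eps_0\le1/(4kB)$ and that the earlier requirements hold. For $n\ge1$ we then have
$$\delta_n\le\vartheta^n\delta_0+2C_3\eps\le1/(2kB).$$
The symmetric matrix $\bar v^{(n)}-a$ has at most $k$ non-zero entries in each row, so its operator norm is at most $1/(2B)$. Thus $\bar v^{(n)}\ge I/(2B)$, and the induction is complete.

By the choice of $J$ we have $\delta_J\le(\delta_0+2C_3)\eps$. With (\ref{score}) this gives the bound on $\hat a$ and $\hat b$. By i), only indices in $S_i$ survive in row $i$. If $j$ survives neither in $v_i^{(J)}$ nor in $\hat U_i$, then both are fixed by $\pi_j$, and $\sigma_{ij}\le2\delta_J+2\|\hat U_i-U_i\|_\infty\lesssim\eps$. The total failure probability is at most $(dN)^{-2}+3J(dN)^{-3}\le1/(dN)$. The operation count is in Remark \ref{cost}.\qed

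\subsection{Proof of the minimax lower bound, Theorem \ref{lower}}\label{pflower}

We first work on $\T^k$ with $U=0$. Fix a non-zero $H_0\in C_c^\infty((-1,1)^k)$ and a small $\beta>0$. For $z\in\T^k$ and $K\geq 1$ let
$$H(x)=\beta K^{-s-1}H_0(K(x-z)),\qquad h=\partial_1H,\qquad a=\mathrm{diag}(1+h,1,\dots,1).$$
Then $\|h\|_{C^s}\lesssim\beta$, so $(a,0)\in\Theta_k$ for small $\beta$. The only non-zero drift component is $b_1=\partial_1h$, and $\|b_1\|_\infty\simeq\beta K^{1-s}$. We claim the Hilbert--Schmidt bound
\begin{equation}\label{HS}
\|P_{D,a}-P_{D,I}\|_{HS}\lesssim\|H\|\lesssim\beta K^{-s-1-k/2}.
\end{equation}
The argument adapts the proof of Theorem 11 in \cite{N24}. Let $Qu=\partial_1(h\partial_1u)$. Split (\ref{duh}) at $D/2$ and take the adjoint of one half. It then suffices to bound
$$T=\int_0^{D/2}P_{t,v}QP_{D-t,v'}\,dt\qquad\text{for }\{v,v'\}=\{a,I\}.$$
Let $(u_j,\lambda_j)$ be orthonormal eigenpairs of $A_{v'}$. By the spectral theorem, $\|Tu_j\|\lesssim e^{-D\lambda_j/2}\|(1+A_v)^{-1}Qu_j\|$. For $\|G\|\le1$ and $u=(1+A_v)^{-1}G$, Lemma \ref{reg} and the Sobolev embedding on $\T^k$ give
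$$|\ip{Qu_j}{u}|=|\ip{H}{\partial_1(\partial_1u_j\,\partial_1u)}|\lesssim\|H\|\,\|u_j\|_{C^2}\|u\|_{H^2}\lesssim\|H\|(1+\lambda_j)^{(r+2)/2}.$$
By the min-max principle the $\lambda_j$ are comparable to the eigenvalues of the Laplacian on $\T^k$. Hence $\sum_je^{-D\lambda_j}(1+\lambda_j)^{r+2}\lesssim1$, and (\ref{HS}) follows.

Now choose $\lfloor d/k\rfloor$ disjoint blocks of $k$ coordinates, and $\lfloor K\rfloor^k$ centres $z$ for which the supports of $H$ are disjoint. For each block and each centre, use the matrix above on that block and the identity elsewhere. This gives $L=\lfloor d/k\rfloor\lfloor K\rfloor^k$ elements of $\Theta_d$ with $U=0$. Their drifts are pairwise at distance at least $c\beta K^{1-s}$.

Their transition operators are tensor products, so by (\ref{HS}) each differs from $P_{D,I}$ by $O(\beta K^{-s-1-k/2})$ in operator norm. Letting $K\to\infty$ shows that the exponent in (\ref{hol}) is optimal.

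Finally take $K$ as in (\ref{rate}), and compare each hypothesis with $a=I$. The coordinates outside the perturbed block are independent of those inside and have the same law under both. The transition density of $P_{D,I}$ on $\T^k$ is bounded below. Bounding the Kullback--Leibler divergence of one transition by its $\chi^2$-divergence, we find in either scheme that the divergence between the laws of the data is at most
$$CN\beta^2K^{-2s-2-k}=C\beta^2\log(dN).$$
From $\log(dN)=\log d+(2s+2+k)\log K+\log\log(dN)$ we get $\log(dN)\lesssim\log(dK)\lesssim\log L$ for $K$ large. For small $\beta$ and $\eps_0$, Fano's inequality \cite[Sec.~2.7.1]{T09} shows that every test among the $L$ hypotheses has maximal error probability at least $1/2$. The separation of the drifts gives the theorem.\qed

\subsection{Proofs of auxiliary results}\label{aux}

\subsubsection{Proof of Lemma \ref{drift}}

Put $\delta=\max_i\|\hat U_i-U_i\|_\infty$. We have $\hat A-A_v=\sum_i(\hat U_i-U_i)\bar v_i\cdot\nabla$, and hence
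\begin{equation}\label{diffA}
|(\hat A-A_v)u|\lesssim\delta\sum_l|\partial_lu|.
\end{equation}
Both semigroups are Markov, and $P_vg(P_v)=q(P_v)A_v-p(P_v)$. So it suffices to show that $\|(e^{-t\hat A}-P_{t,v})F\|_\infty\le C_\eta\delta$ for $t\le mD$, where $F$ is the real or imaginary part of $e_\xi$ or of $A_ve_\xi$. By Duhamel's formula and (\ref{diffA}), this follows once we know that $u=P_{t,v}F$ satisfies $\sum_l|\partial_lu|\le C_\eta$ for $t\le mD$.

We use Bernstein's gradient method with weights. Let $n_l$ be the smaller of $d$ and the graph distance from $l$ to the support of $\xi$, and let $\omega_l=(4k)^{n_l}$. Weights of adjacent vertices are comparable, and
$$\sum_l\omega_l^{-1}\le2\sum_{n\ge0}(2k)^n(4k)^{-n}+d\,4^{-d}\le5.$$
Write $-A_v=\bar v:\nabla^2+b'\cdot\nabla$ and set $V=\sum_l\omega_l(\partial_lu)^2$. The coefficients and $F$ are in $C^{s-1}$ with $s>4$, so Schauder theory justifies the identity
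$$(\partial_t+A_v)V=-2\sum_l\omega_l\,\bar v\nabla\partial_lu\cdot\nabla\partial_lu+2\sum_l\omega_l\,\partial_lu\,\big(\partial_l\bar v:\nabla^2u+\partial_lb'\cdot\nabla u\big).$$
The derivatives $\partial_l\bar v_{ij}$ and $\partial_lb'_i$ are bounded, and vanish unless all their indices are within distance two of $l$. With $V'=\sum_l\omega_l|\nabla\partial_lu|^2$, the right hand side is therefore at most
$$-B^{-1}V'+C\sqrt{VV'}+CV\le C'V.$$
At time zero $V\lesssim1$, since $F$ depends only on coordinates within bounded distance of the support of $\xi$. The maximum principle gives $V\lesssim e^{C't}$. By the Cauchy--Schwarz inequality, $\sum_l|\partial_lu|\le\sqrt{5V}\le C_\eta$.\qed

\subsubsection{Proof of Lemma \ref{mix}}

Substituting $u=e^{U/2}w$ gives
$$\int|\nabla u|^2e^{-U}dx=\int|\nabla w|^2+\big(\tfrac14|\nabla U|^2-\tfrac12\Delta U\big)w^2\,dx\ge\int|\nabla w|^2-\tfrac12dBw^2\,dx.$$
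By the min-max principle, $\lambda_j(A_a)\ge\lambda_j(-\Delta)/B-d/2$. Hence
$$\mathrm{tr}\,e^{-2A_a}\le e^d\Big(\sum_{n\in\mathbb Z}e^{-2n^2/B}\Big)^d\le e^{Cd}.$$
Let $\varrho_t$ be the density of $(X_0,X_t)$ with respect to $\mu\otimes\mu$. Integrating against that measure, Jensen's inequality gives
$$\int\varrho_1\log\varrho_1\le\log\int\varrho_1^2=\log\mathrm{tr}\,e^{-2A_a}\le Cd.$$
The logarithmic Sobolev inequality and $a\ge I/B$ imply $\mathrm{Ent}_\mu(P_{t,a}F)\le e^{-4t/B^2}\mathrm{Ent}_\mu(F)$ for $F\ge0$, see \cite[Theorem 5.2.1]{BGL14}. Apply this to $F=\varrho_1(x,\cdot)$ and integrate in $x$ to obtain $\int\varrho_t\log\varrho_t\le Cd\,e^{-4(t-1)/B^2}$. Pinsker's inequality concludes the proof.\qed

\end{document}
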